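\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Splitting theorems under the null energy condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove splitting theorems for globally hyperbolic, null geodesically complete spacetimes satisfying the null energy condition. Suppose that a compact hypersurface $S$ cuts a Cauchy surface into two noncompact parts. If one null expansion of $S$ does not change sign, or if light crosses $S$ in finite time, then the whole spacetime is a warped product of a Lorentzian surface and a compact Riemannian manifold, possibly twisted by a Killing field. In dimension four, on a complete Cauchy surface, the dominant energy condition can replace these assumptions if it is strict on $S$. No asymptotic conditions are imposed.

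As an application we determine all null geodesically complete, spatially closed, four-dimensional vacuum spacetimes with positive cosmological constant and infinite fundamental group. They are covered by the Nariai spacetime or by one of its rotating versions.
\end{abstract}

\maketitle

\section{Introduction}

Splitting theorems identify the spaces for which a comparison argument is borderline. The model is the theorem of Cheeger and Gromoll \cite{CG}, by which a complete manifold with non-negative Ricci curvature and two ends is the product of a line and a compact manifold. In general relativity such results also single out the spacetimes that escape the singularity theorems. The classical Lorentzian versions \cite{Esc,Gal89,New} start from a timelike line and non-negative timelike Ricci curvature. Graf \cite{Graf} treated hypersurfaces and other lower bounds.

\begin{thm*}[Splitting along a hypersurface]
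Let $(M^n,g)$ be globally hyperbolic with
\begin{equation}\label{eq:kappa}
\Ric(v,v)\geq-(n-1)\kappa\,g(v,v)\quad\text{for all timelike }v.
\end{equation}
Let $\Sigma$ be a connected, spacelike, acausal, future causally complete hypersurface of mean curvature at most $\beta$, where $\kappa>0$ or $\beta\leq-(n-1)\sqrt{|\kappa|}$. If some $\Sigma$-ray has the greatest length that these bounds permit, then $I^+(\Sigma)$ is a warped product of an interval and $\Sigma$.
\end{thm*}

For $\kappa=0$ the theory has been driven by Bartnik's conjecture \cite{Bar} that a timelike geodesically complete closed universe is a static product. A proof was announced in \cite{MO}; for other recent work on the conjecture see \cite{Min,GLO}. We do not use these results.

A positive cosmological constant corresponds to $\kappa<0$, and here much less is known. The warped products in the theorem above are then geodesically incomplete, so it does not describe singularity-free universes. The literal analogue of Bartnik's conjecture is false, because de Sitter space is stable \cite{Fri}. It is known, however, that topology matters. Closed universes with infinite fundamental group are incomplete under suitable assumptions on conformal infinity \cite{AG}, or if they expand in all directions \cite{GL}. The Nariai spacetime $dS_2\times S^2$ shows that there are exceptions when such assumptions are dropped. We find all of them in the vacuum case.

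\begin{thm*}[Rigidity of the Nariai universes]
Let $(M^4,g)$ be globally hyperbolic and null geodesically complete, with compact Cauchy surfaces and $\Ric=\lambda g$, $\lambda>0$. Then either the Cauchy surfaces are diffeomorphic to a spherical space form, or $M$ is isometrically covered by the Nariai spacetime, a rotating Nariai spacetime, or the ultracold limit of the latter.
\end{thm*}

This follows from a general splitting theorem. Its curvature hypothesis is the null energy condition, which is implied by \eqref{eq:kappa} for every $\kappa$. Under this condition Galloway's null splitting theorem \cite{Gal00} produces one totally geodesic null hypersurface from a null line, but it does not determine the metric away from that hypersurface. In the presence of two ends, the rigidity extends to all of spacetime.

\begin{thm*}[Splitting under the null energy condition]
Let $(M^n,g)$, $n\geq3$, be globally hyperbolic and null geodesically complete, and assume the null energy condition. Let $S$ be a compact connected hypersurface that divides a Cauchy surface $\Sigma$ into two noncompact parts. Assume one of the following.
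\begin{enumerate}
\item[(a)] One of the two null expansions of $S$ does not change sign.
\item[(b)] In some foliation $M=\R\times\Sigma$ by Cauchy surfaces, every point of $\{t_1\}\times S$ lies in the past of every point of $\{t_2\}\times S$, for some $t_1<t_2$.
\item[(c)] $n=4$, $\Sigma$ is complete and orientable, and the dominant energy condition holds on $\Sigma$, strictly on $S$.
\end{enumerate}
Then $M=B\times N$ and
\begin{equation}\label{eq:model}
g=\Gamma\,g_B+h(dx+\fa K,\,dx+\fa K).
\end{equation}
Here $(B,g_B)$ is a simply connected Lorentzian surface, $d\fa$ is its area form, $(N,h)$ is a compact Riemannian manifold, $\Gamma$ is a positive function on $N$, and $K$ is a Killing field of $h$ that preserves $\Gamma$.
\end{thm*}

Case (a) is a rigid form of the singularity theorems of Penrose, Gannon and Lee \cite{Pen,Gan,Lee}. Case (b) is a form of topological censorship \cite{FSW} without asymptotic or flare-out conditions: the only complete wormholes of this kind that obey the null energy condition are the spacetimes \eqref{eq:model}. For Einstein metrics we show that $g_B$ has constant non-negative curvature. In particular, a Ricci-flat spacetime satisfying (a) or (b) is the product of the Minkowski plane and a compact Ricci-flat manifold.

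The closest earlier result known to us is due to Galloway and Graf \cite{GG}. For spacetimes asymptotic to $AdS_2\times S^2$ they obtained two transverse foliations by totally geodesic null hypersurfaces. We construct such foliations without asymptotics and then integrate them to \eqref{eq:model}. Several steps use known ideas. Rigidity along one null hypersurface comes from \cite{Gal00}, compare \cite{EGP}. The local foliation by marginally trapped surfaces follows \cite{Gal08}. The dependence of the transversal expansion on the cross-section of a horizon was studied in \cite{Mars}. In vacuum, the local relation between foliations by non-expanding horizons and near-horizon geometries was found in \cite{PLJ,LSW}, and $\Gamma$ is the function that appears in \cite{DL}. The final identification of the four-dimensional Einstein metrics is taken from \cite{CRT,KL09}.

\bigskip

Sections \ref{sec:def} and \ref{sec:comp} contain the definitions and the results that we quote. In section \ref{sec:fronts} we show that a surface as in (a) generates a totally geodesic null hypersurface, and that such hypersurfaces come in one-parameter families. Section \ref{sec:split} proves the splitting in case (a), and section \ref{sec:nosign} reduces (b) and (c) to (a). Einstein spacetimes are treated in section \ref{sec:einstein}.

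\subsection*{Notation}
Throughout, $(M,g)$ is a smooth, connected, time oriented, globally hyperbolic spacetime of dimension $n\geq3$. A \emph{Cauchy surface} is a smooth spacelike Cauchy hypersurface, and $\nn$ is its future unit normal. Submanifolds have no boundary unless stated otherwise. By \cite{BS}, any Cauchy surface $\Sigma$ is the slice $\{t=0\}$ of a decomposition $M=\R\times\Sigma$ in which all slices are Cauchy surfaces and $\partial_t$ is future timelike. We use freely that $J^\pm(A)$ is closed for closed $A\subset\Sigma$, and that $J^\pm(C)\cap J^\mp(\Sigma)$ is compact for compact $C\subset M$. Our curvature convention is $\mathbf R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$.

\section{Definitions}\label{sec:def}

\begin{defn}[Null regularity]
We call $(M,g)$ \emph{null regular} if it is null geodesically complete and $\Ric(k,k)\geq0$ for all null vectors $k$.
\end{defn}

Null regularity and global hyperbolicity pass to covering spaces.

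Let $S$ be a compact, connected, two-sided hypersurface in a Cauchy surface $\Sigma$, with unit normal $\nu$. Its future null normals are $k=\nn+\nu$ and $l=\nn-\nu$, and its null expansions are $\theta_k=\tr_S\nabla k$ and $\theta_l=\tr_S\nabla l$. Their signs do not change when $k$ and $l$ are multiplied by positive functions.

\begin{defn}[Necks]
The hypersurface $S$ is \emph{essential} if it is not the boundary of a compact domain in $\Sigma$. It is a \emph{neck} if it is essential and separates $\Sigma$. In that case $\Sigma_-$ and $\Sigma_+$ denote the closures of the two components of $\Sigma\setminus S$, with $\nu$ pointing into $\Sigma_+$. Both are noncompact. We say that $S$ has \emph{signed expansion} if, for a suitable choice of $\nu$, either $\theta_k\leq0$ on $S$ or $\theta_k\geq0$ on $S$.
\end{defn}

\begin{defn}[Twisted warped products]\label{def:model}
Let $(B,g_B)$ be a simply connected Lorentzian surface and $\fa$ a one-form on $B$ such that $d\fa$ is an area form of $g_B$. Let $(N,h)$ be a compact connected Riemannian manifold, $\Gamma>0$ a function on $N$, and $K$ a Killing field of $h$ with $K\Gamma=0$. The \emph{twisted warped product} of these data is $B\times N$ with the metric \eqref{eq:model}. That is, for $Y\in TB$ and $X\in TN$,
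\[
g(Y+X,Y+X)=\Gamma\,g_B(Y,Y)+h\bigl(X+\fa(Y)K,\,X+\fa(Y)K\bigr).
\]
\end{defn}

For $K=0$ this is the warped product $\Gamma g_B+h$. Define $\kappa_B$ by $\Ric_{g_B}=\kappa_Bg_B$, and let $Y^h=Y-\fa(Y)K$ be the horizontal lift of $Y$. The usual warped product and Kaluza--Klein formulas (compare \cite{KL13,DL}) give
\begin{align}
\Ric(Y^h,Y^h)&=\Bigl(\kappa_B-\frac12\Delta\Gamma+\frac{|K|^2}{2\Gamma}\Bigr)g_B(Y,Y),\label{eq:richor}\\
\Ric|_{TN}&=\Ric_h-\frac{\nabla^2\Gamma}{\Gamma}+\frac{d\Gamma\otimes d\Gamma-K^\flat\otimes K^\flat}{2\Gamma^2},\label{eq:ricver}
\end{align}
where all operators and norms on the right refer to $h$.

\section{Comparison results}\label{sec:comp}

We begin with Galloway's maximum principle and null splitting theorem \cite[Sections 3 and 4]{Gal00}, in the form in which we need them. A \emph{null line} is an inextendible achronal null geodesic.

\begin{thm}[Null comparison]\label{thm:gal}
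Let $(M,g)$ be null regular.
\begin{enumerate}
\item Let $\gamma$ be a future inextendible null geodesic and $P=I^-(\gamma)$. Every point of $\partial P$ is the initial point of a future inextendible null geodesic in $\partial P$. If a smooth null hypersurface with non-positive future expansion is disjoint from $P$ and meets $\partial P$ at $p$, then it coincides with $\partial P$ near $p$.
\item If $\eta$ is a null line, then the components of $\partial I^+(\eta)$ and $\partial I^-(\eta)$ that contain $\eta$ coincide. They form a smooth, achronal, totally geodesic null hypersurface which is closed as a subset of $M$.
\end{enumerate}
\end{thm}

The next statement is a consequence of the Krein--Rutman theorem; see \cite[Sections 3 and 4]{AMS}.

\begin{prop}[Principal eigenvalue]\label{prop:eigen}
Let $L=-\Delta+X+q$ on a compact connected Riemannian manifold, where $X$ is a vector field and $q$ a function. Then $L$ has exactly one eigenvalue $\lambda_1$ with a positive eigenfunction. It is real, its eigenspace is one-dimensional, and $L$ and its adjoint have the same $\lambda_1$. If $S\subset\Sigma$ has $\theta_k=0$, then the linearization of $\theta_k$ with respect to normal graphs over $S$ in $\Sigma$ is an operator of this form.
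\end{prop}

The following existence theorem is used only in case (c). It is due to Andersson and Metzger \cite{AM} and Eichmair \cite{Eic}. The inequality is the consequence of stability found by Galloway and Schoen \cite{GS}.

\begin{thm}[Marginally trapped surfaces]\label{thm:mots}
Let $(W,\gamma)$ be a compact, connected, oriented Riemannian three-manifold with boundary, and let $A$ be a symmetric two-tensor on $W$. For a cooriented surface $T$ put $\theta=\dv_T\nu+\tr_TA$. Suppose that $\partial W$ is the disjoint union of nonempty compact surfaces $\partial_\pm W$, with $\theta<0$ on $\partial_-W$ for the inward normal and $\theta>0$ on $\partial_+W$ for the outward normal. Then the interior of $W$ contains a compact, embedded, cooriented surface $T$, homologous to $\partial_-W$, such that $\theta=0$ and
\begin{equation}\label{eq:stab}
\int_T|\nabla\psi|^2+\bigl(\kappa_T-\mu+|J|\bigr)\psi^2\geq0\qquad\text{for all }\psi\in C^\infty(T).
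\end{equation}
Here $\kappa_T$ is the Gauss curvature of $T$, $2\mu=\mathrm{scal}_\gamma+(\tr A)^2-|A|^2$ and $J=\dv(A-(\tr A)\gamma)$.
\end{thm}

When $\gamma$ and $A$ are the metric and second fundamental form of a Cauchy surface, $\theta=\theta_k$, and $\mu$ and $J$ are the energy and momentum densities of the Einstein tensor. The dominant energy condition on $\Sigma$ is the inequality $\mu\geq|J|$.

Finally we recall the causal argument behind Penrose's theorem.

\begin{lem}[Existence of rays]\label{lem:ray}
Let $A$ be a closed subset of a Cauchy surface $\Sigma$ such that $\partial A$ is compact and nonempty and $\Sigma\setminus A$ is not relatively compact. Then some future inextendible null geodesic starts on $\partial A$ and does not meet $I^+(A)$. The time-reversed statement also holds.
\end{lem}

\begin{proof}
Every point of $\partial J^+(A)$ with $t>0$ is the endpoint of a null geodesic that starts on $\partial A$ and avoids $I^+(A)$. Let $T>0$. Since $J^+(\partial A)\cap\{t\leq T\}$ is compact, it is disjoint from $[0,T]\times\{x\}$ for some $x\in\Sigma\setminus A$. This segment therefore stays outside $J^+(A)$. As $\{T\}\times A\subset J^+(A)$, the connected slice $\{t=T\}$ meets $\partial J^+(A)$. We obtain null geodesics from $\partial A$ to $\{t=T\}$ that avoid the open set $I^+(A)$. Their initial directions subconverge as $T\to\infty$, and the limit geodesic has the required properties.
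\end{proof}

\section{Rigidity along a single neck}\label{sec:fronts}

In this section and the next, $(M,g)$ is null regular.

\begin{prop}\label{prop:front}
Let $S\subset\Sigma$ be a neck with $\theta_k\leq0$ or $\theta_k\geq0$. Then $\theta_k=0$, and $(r,x)\mapsto\exp_x(rk)$ properly embeds $\R\times S$ onto an achronal, totally geodesic null hypersurface $H$. The components of $M\setminus H$ are
\begin{equation}\label{eq:sides}
H^+=I^+(\Sigma_-)\cup\bigl(J^-(\Sigma)\setminus J^-(\Sigma_+)\bigr),\qquad
H^-=I^-(\Sigma_+)\cup\bigl(J^+(\Sigma)\setminus J^+(\Sigma_-)\bigr).
\end{equation}
They satisfy $J^\pm(H^\pm)=H^\pm$ and $I^\pm(H)\subset H^\pm$.
\end{prop}

\begin{proof}
Reversing time replaces $k$ by $-k$ and exchanges $\Sigma_\pm$, so we may assume $\theta_k\leq0$. Put $\gamma_x(r)=\exp_x(rk)$, and let $Z$ be the closed set of $x\in S$ for which $\gamma_x([0,\infty))$ avoids $I^+(\Sigma_-)$. Every other future null geodesic starting on $S$ enters $I^+(\Sigma_-)$ at once, so $Z\neq\emptyset$ by Lemma \ref{lem:ray}.

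We claim that $Z$ is open. Let $x\in Z$ and $P=I^-(\gamma_x)$, so that $P\cap J^+(\Sigma_-)=\emptyset$. For small $\delta$, the points $\gamma_y(r)$ with $y\in S$ and $0<r<2\delta$ form a smooth null hypersurface in $J^+(\Sigma_-)$. Its expansion is non-positive by the Raychaudhuri equation, and it meets $\partial P$ at $\gamma_x(\delta)$. By Theorem \ref{thm:gal}(1) it agrees with $\partial P$ near that point. For $y$ near $x$, the null geodesic in $\partial P$ that starts at $\gamma_y(\delta)$ must then be $\gamma_y$. Since $\overline P$ is disjoint from $I^+(\Sigma_-)$, we get $y\in Z$.

Hence $Z=S$, and no $\gamma_x$ has a focal point for $r>0$. The expansion $\theta$ and the shear $\sigma$ are therefore defined for all $r\geq0$, and they satisfy
\[
\theta'=-\frac{\theta^2}{n-2}-|\sigma|^2-\Ric(k,k),\qquad\theta(0)\leq0 .
\]
A negative value of $\theta$ would lead to blow-up, so $\theta$ and $\sigma$ vanish for $r\geq0$. In particular $\theta_k=0$ on $S$, and the time-reversed argument applies to $r\leq0$. Thus
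\[
H\cap I^+(\Sigma)=\partial J^+(\Sigma_-)\cap I^+(\Sigma),\qquad H\cap I^-(\Sigma)=\partial J^-(\Sigma_+)\cap I^-(\Sigma).
\]
It follows that $M\setminus H$ is the disjoint union of the open sets \eqref{eq:sides}, each of which has boundary $H$. The relations $J^\pm(H^\pm)=H^\pm$ are immediate from \eqref{eq:sides}. They imply $I^\pm(H)\subset H^\pm$, so $H$ is achronal. Each $H^\pm$ is connected, because each of its points is joined within it to the connected set $\Sigma_\mp\setminus S$.

The exponential map is an immersion because there are no focal points. It is injective because an achronal set contains no broken null geodesic. It is proper because $S$ is compact and $t\to\pm\infty$ along every $\gamma_x$.
\end{proof}

\begin{defn}[Fronts]
A hypersurface $H$ as in Proposition \ref{prop:front} is called a \emph{front}. A \emph{cross-section} of $H$ is a smooth graph $\{r=\varphi(x)\}$ over $S$.
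\end{defn}

Since $H$ is totally geodesic, its generators identify all cross-sections isometrically.

\begin{lem}\label{lem:section}
Let $H$ be a front. For every Cauchy surface $\Sigma'$, the intersection $H\cap\Sigma'$ is a neck in $\Sigma'$ that generates $H$. Every cross-section of $H$ is of this form.
\end{lem}

\begin{proof}
Each generator meets $\Sigma'$ once and transversally. So $H\cap\Sigma'$ is a cross-section, and the part $C$ of $H$ between $\Sigma$ and $\Sigma'$ is compact. The cross-section separates $\Sigma'$ into the sets $H^\pm\cap\Sigma'$. A line $\R\times\{x\}$ with $x\in H^\pm\cap\Sigma$ meets either $C$ or $H^\pm\cap\Sigma'$. Hence neither of the sets $H^\pm\cap\Sigma'$ is relatively compact.

Two causally related points of $H$ lie on a common generator, so every cross-section is acausal. A sufficiently thin spacelike collar of it is then acausal too, by compactness, closedness of the causal relation and strong causality. By \cite[Theorem 1.1]{BS}, every compact acausal spacelike hypersurface with boundary extends to a Cauchy surface.
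\end{proof}

Fix a Cauchy surface $\Sigma$, and give the set of fronts the topology of smooth convergence of their cooriented sections in $\Sigma$. This topology does not depend on $\Sigma$. We call a connected component of this space a \emph{family}.

\begin{prop}\label{prop:family}
A family $\mathcal F$ can be written as $(H_u)_{u\in I}$, with $I$ an open interval, in such a way that $H_{u'}\subset H_u^+$ and $H_u\subset H_{u'}^-$ for $u<u'$. The union $U$ of its members is open, and $u:U\to I$ is a smooth submersion.
\end{prop}

\begin{proof}
Let $H$ be a front and $S=H\cap\Sigma$. Write $\theta[\varphi]$ for the expansion $\theta_k$ of the normal graph of $\varphi$ over $S$ in $\Sigma$. Let $L$ be the linearization of $\theta$ at $0$, with principal eigenvalue $\lambda_1$ and positive eigenfunction $\varphi_1$. Small graphs are necks. If $\lambda_1\neq0$, then $\theta[\varepsilon\varphi_1]$ has no zeros for small $\varepsilon>0$, contradicting Proposition \ref{prop:front}. So $\lambda_1=0$.

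The kernels of $L$ and of its adjoint are then spanned by positive functions. Consequently the map
\[
C^{2,\alpha}(S)\times\R\to C^{0,\alpha}(S)\times\R,\qquad(\varphi,c)\mapsto\Bigl(\theta[\varphi]-c,\ \int_S\varphi\Bigr)
\]
has invertible derivative at $(0,0)$. The small graphs of constant expansion therefore form a smooth curve $S_s$ through $S$, whose velocity at $s=0$ is a positive multiple of $\varphi_1$. By Proposition \ref{prop:front} all these constants vanish. So the space of fronts is a metrizable one-dimensional manifold, and the sides $\Sigma_-$ are strictly nested along it. Thus a family is an interval, which we orient so that $\Sigma_-$ shrinks as $u$ increases.

For $u<u'$ we have $H_{u'}\cap\Sigma\subset H_u^+$ and $H_u\cap\Sigma\subset H_{u'}^-$. The first inclusion shows that the two fronts are disjoint in $J^+(\Sigma)$, and the second that they are disjoint in $J^-(\Sigma)$. The asserted inclusions follow by connectedness.

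Finally, consider the injective map $(u,r,x)\mapsto\exp(rk)$ obtained by starting from the necks $H_u\cap\Sigma$. Its $u$-derivative is a Jacobi field $Y$ of a variation through null geodesics, so $g(Y,k)$ is constant along each generator. This constant is nonzero because the necks move with nonzero normal speed. Hence the map is a diffeomorphism onto an open set.
\end{proof}

\section{A splitting theorem for necks with signed expansion}\label{sec:split}

Let $\mathcal F=(H_u)_{u\in I}$ be a family with union $U$. From now on we normalize the generators by $k=-\nabla u$, which is a future directed, geodesic null vector field. Let $r$ be its flow parameter, measured from a Cauchy surface. By null completeness we obtain coordinates $(u,r,x)\in I\times\R\times S$ on all of $U$, in which $k=\partial_r$ and
\begin{equation}\label{eq:kundt}
g=-2\,du\,(dr+W)+\Psi\,du^2+h_u .
\end{equation}
Here $W$ is a one-form on $S$ depending on $(u,r)$. The metric $h_u$ on $S$ is independent of $r$, because $H_u$ is totally geodesic. Define a one-form $\omega$ on each $H_u$ by
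\begin{equation}\label{eq:omega}
\nabla_Xk=\omega(X)\,k,\qquad X\in TH_u .
\end{equation}

\begin{lem}\label{lem:omega}
We have $\omega(k)=0$ and $\mathcal L_k\omega=0$. Thus $\omega$ is the pull-back of a one-form $\omega_u$ on $S$, and $W=W_0+2r\omega_u$ with $W_0$ independent of $r$.
\end{lem}

\begin{proof}
The first identity holds because $k$ is geodesic. The Raychaudhuri equation gives $\Ric(k,k)=0$. Let $X$ be tangent to a cross-section, and let $l$ be the null normal of that cross-section with $g(k,l)=-1$. The vectors $k+\varepsilon X+\frac12\varepsilon^2|X|^2l$ are null, so the null energy condition forces $\Ric(k,X)=0$.

By \eqref{eq:omega}, $\mathbf R(X,Y)k=d\omega(X,Y)k$ for $X,Y$ tangent to $H_u$. Taking the trace gives $\Ric(k,X)=d\omega(k,X)$. Hence $\mathcal L_k\omega=\iota_kd\omega=0$. Finally, the Koszul formula for \eqref{eq:kundt} gives $\omega(\partial_A)=-g(\nabla_{\partial_A}\partial_r,\partial_u)=\frac12\partial_rW_A$.
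\end{proof}

The next lemma shows that every point of a front also lies on a front moving in the opposite direction.

\begin{lem}\label{lem:transversal}
There are smooth functions $\varphi_u(x)$ and $\Gamma_u(x)>0$ on $I\times S$, with $\Gamma_u$ of mean value one on $(S,h_u)$, such that the cross-sections of $H_u$ with $\theta_l=0$ are exactly
\begin{equation}\label{eq:Suc}
S(u,c)=\{r=\varphi_u+c\,\Gamma_u\},\qquad c\in\R .
\end{equation}
\end{lem}

\begin{proof}
We compute $\theta_l$ for the cross-section $\{r=\varphi\}$ of $H_u$, where $g(k,l)=-1$. Deform it by replacing $u$ with $u+\varepsilon\eta(x)$ and keeping $r=\varphi(x)$. The normal part of the variation field is $\eta l$ plus a multiple of $k$. Since $\theta_k=0$, the first variation of area is $\int\eta\,\theta_l$. By \eqref{eq:kundt}, the first variation of the induced metric is
\[
\eta\,\partial_uh_u-d\eta\otimes(d\varphi+W)-(d\varphi+W)\otimes d\eta ,
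\]
with $W$ evaluated at $r=\varphi$. Integrating by parts and using Lemma \ref{lem:omega}, we find
\[
\theta_l=P_u\varphi+\dv W_0+\tfrac12\tr\partial_uh_u,\qquad P_u\varphi:=\dv(d\varphi+2\varphi\,\omega_u),
\]
where traces and divergences refer to $h_u$.

The adjoint of $P_u$ annihilates the constants. By Proposition \ref{prop:eigen} and the Fredholm alternative, the range of $P_u$ consists of the functions of mean zero, and its kernel is spanned by a positive function $\Gamma_u$. So there is a unique $\varphi_u$ of mean zero for which $\theta_l$ is constant. The corresponding cross-section is a neck by Lemma \ref{lem:section}. Proposition \ref{prop:front}, applied with the normal $l$, shows that the constant is zero. This proves \eqref{eq:Suc}. The normalized solutions $\varphi_u$ and $\Gamma_u$ depend smoothly on $u$ because the kernel of $P_u$ has constant dimension.
\end{proof}

By Proposition \ref{prop:front}, each $S(u,c)$ generates a front in the direction $l$. These fronts depend continuously on $(u,c)\in I\times\R$, so they belong to one family $\mathcal F'=(H'_v)$. We call it the \emph{opposite} family.

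\begin{prop}\label{prop:global}
Each of the families $\mathcal F$ and $\mathcal F'$ foliates all of $M$.
\end{prop}

\begin{proof}
Let $U'$ be the union of $\mathcal F'$. The sections \eqref{eq:Suc} fill $U$, so $U\subset U'$. Moreover, $S(u,c)$ is a cross-section of a member of $\mathcal F'$ on which the transversal expansion $\theta_k$ vanishes. By Lemma \ref{lem:transversal} applied to $\mathcal F'$, the family opposite to $\mathcal F'$ contains $H_u$, and so it equals $\mathcal F$. Therefore $U=U'$.

Choose a Cauchy surface $\Sigma$ that contains one of the sections $S(u_0,c_0)$, and let $H'_{v_0}$ be the front which this section generates in the direction $l$. By \eqref{eq:sides},
\begin{equation}\label{eq:opp}
H_{u_0}^{\pm}\cap\Sigma=(H'_{v_0})^{\mp}\cap\Sigma .
\end{equation}
Suppose that some $p\in\Sigma$ lies in $\overline U\setminus U$. Then $p$ lies on no member of either family, so the side on which it lies is constant along each family. By \eqref{eq:opp}, after exchanging the families if necessary,
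\[
p\in H_u^-\ \text{ for all }u,\qquad p\in(H'_v)^+\ \text{ for all }v .
\]
Take $q\in I^+(p)$. Since $p\in\overline U$, we have $q\in I^+(H_u)\subset H_u^+$ for some $u$. A timelike curve from $p$ to $q$ therefore meets $H_u$ at a point $z$. As $U=U'$, this point lies on some $H'_v$. But $z\in I^+(p)\subset(H'_v)^+$, a contradiction. So $U\cap\Sigma$ is open and closed in $\Sigma$, which means that $\Sigma\subset U$. In particular $H_{u_*}^+\cap\Sigma=\{u>u_*\}\cap\Sigma$ for every $u_*\in I$.

Now let $z\in I^+(\Sigma)$, and let $u_*$ be the maximum of $u$ on the compact set $J^-(z)\cap\Sigma$. Then $z\notin H^-_{u_*}$, because $J^-(z)$ meets $H_{u_*}$. Also $z\notin H^+_{u_*}$, since otherwise \eqref{eq:sides} would give points of $I^-(z)\cap\Sigma$ with $u>u_*$. Hence $z\in H_{u_*}$. The points of $I^-(\Sigma)$ are treated in the same way.
\end{proof}

It remains to integrate the double foliation.

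\begin{thm}[Splitting along a neck]\label{thm:split}
Let $(M,g)$ be null regular, and let $S$ be a neck with signed expansion. Then $(M,g)$ is isometric to a twisted warped product $B\times N$, where $(N,h)$ is $S$ with its induced metric. The surface $(B,g_B)$ is globally hyperbolic and null geodesically complete. It has global null coordinates whose level sets are connected.
\end{thm}

\begin{proof}
Let $\mathcal F$ be the family of the front generated by $S$, and $\mathcal F'$ the opposite family. By Proposition \ref{prop:global} their parameters $u$ and $v$ are smooth functions on $M$.

\emph{Step 1: the fibration.} By Lemma \ref{lem:transversal}, $(u,c,x)$ are global coordinates on $M$. So
\[
\pi=(u,c):M\to B:=I\times\R
\]
is a trivial fibre bundle with fibres $S(u,c)$. Let $\Gamma$ be the function on $M$ given by $\Gamma_u(x)$. It is constant along $k$ and has mean value one on each fibre, and \eqref{eq:Suc} gives $k(c)=1/\Gamma$.

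The function $v$ is constant on the fibres. Since $k$ is transversal to the fronts $H'_v$, we have $\partial_cv=\Gamma\,k(v)>0$. Hence $(u,v)$ are global coordinates on $B$. Their level sets are the images of the fronts and so are connected. The fibres are the intersections $H_u\cap H'_v$, so the construction is symmetric in the two families.

Call a vector horizontal if it is orthogonal to the fibres. Let $e_u$ and $e_v$ be the horizontal lifts of $\partial_u$ and $\partial_v$. They are tangent to the generators of $H'_v$ and $H_u$, respectively. Thus their flows map fibres isometrically to fibres. It follows that
\[
F:=[e_u,e_v]
\]
is vertical and restricts to a Killing field on every fibre.

\emph{Step 2: the warping function.} Put $b=1/\partial_cv$, a positive function on $B$. The gradients of $u$ and $v$ are null and horizontal, with $g(\nabla u,\nabla v)=-k(v)=-1/(\Gamma b)$. Therefore the horizontal part of $g$ is
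\[
\Gamma g_B,\qquad g_B:=-2b\,du\,dv ,
\]
and $k=(\Gamma b)^{-1}e_v$. Exchanging the families, the horizontal part is also $-2\Gamma'b'\,du\,dv$, where $b'$ is a function on $B$, and $\Gamma'$ is constant along $e_u$ and has mean value one on each fibre. Averaging $\Gamma b=\Gamma'b'$ over the fibres gives $b=b'$ and $\Gamma=\Gamma'$. Consequently
\begin{equation}\label{eq:Gamma}
e_u\Gamma=e_v\Gamma=0,\qquad\text{and hence}\qquad F\Gamma=0 .
\end{equation}

\emph{Step 3: the Killing field.} Let $X$ be vertical. The brackets $[X,e_u]$ and $[X,e_v]$ are vertical and $g(e_u,e_v)=-\Gamma b$, so the Koszul formula gives
\[
2g(\nabla_Xe_v,e_u)=-b\,X\Gamma+g(F,X).
\]
We have $\omega(X)=-g(\nabla_Xk,e_u)$ and $k=(\Gamma b)^{-1}e_v$. Therefore
\[
2\omega(X)=-\frac{X\Gamma}{\Gamma}-\frac{g(F,X)}{\Gamma b}.
\]
In terms of $K:=F/b$ this says that, on every fibre,
\begin{equation}\label{eq:K}
K^\flat=-(d\Gamma+2\Gamma\omega).
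\end{equation}
By Lemma \ref{lem:omega} and \eqref{eq:Gamma}, the right-hand side is invariant under the flow of $e_v$. So is the metric of the fibres, and hence $[e_v,K]=0$. Exchanging the families replaces $K$ by $-K$ and gives $[e_u,K]=0$.

\emph{Step 4: the product structure.} Choose a one-form $\fa=\fa_u\,du+\fa_v\,dv$ on $B$ with $d\fa=-b\,du\wedge dv$, which is an area form of $g_B$. Then
\[
[e_u+\fa_uK,\ e_v+\fa_vK]=F+(\partial_u\fa_v-\partial_v\fa_u)K=0 .
\]
These two vector fields therefore span a flat connection on $\pi$. The fibres are compact and $B$ is simply connected, so this connection gives a trivialization $M=B\times N$ in which the two fields are $\partial_u$ and $\partial_v$. Their flows preserve the fibre metric, $\Gamma$ and $K$. So these three objects are defined on $N$, and $K\Gamma=0$ by \eqref{eq:Gamma}. The horizontal lift of $Y\in TB$ is $Y-\fa(Y)K$, and thus $g$ has the form \eqref{eq:model}.

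The null geodesics of $B$ are the projections of the generators of the fronts. The vector fields $-\nabla u$ and $-\nabla v$ of $M$ project to $\Gamma^{-1}$ times those of $B$, and $\Gamma$ is constant along generators. So $B$ is null complete. It is causal, because $u+v$ is a time function. Causal curves of $M$ project to causal curves of $B$, and causal curves of $B$ have causal horizontal lifts. Hence
\[
J^+(p)\cap J^-(q)=\pi\bigl(J^+(\pi^{-1}(p))\cap J^-(\pi^{-1}(q))\bigr)
\]
is compact for all $p,q\in B$, and $B$ is globally hyperbolic.
\end{proof}

\begin{cor}\label{cor:essential}
Let $(M,g)$ be null regular, and let $S\subset\Sigma$ be an essential hypersurface with signed expansion. If $\Sigma$ is noncompact, then $S$ is a neck and $M$ is a twisted warped product. If $\Sigma$ is compact, then an infinite cyclic cover of $M$ is a twisted warped product.
\end{cor}

\begin{proof}
If $S$ separates, it is a neck and Theorem \ref{thm:split} applies. Otherwise let $\hat\Sigma$ be the infinite cyclic cover obtained by gluing copies of $\Sigma$ cut along $S$. A lift of $S$ is a neck in $\hat\Sigma$, so Theorem \ref{thm:split} applies to the corresponding cover of $M$. As in the proof of Proposition \ref{prop:global}, its Cauchy surfaces are diffeomorphic to $\R\times S$, so $\hat\Sigma$ has exactly two ends. If $\Sigma$ were noncompact, each copy would contribute a further end. Hence $\Sigma$ is compact.
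\end{proof}

\begin{rem}
Null regularity does not force $g_B$ to have constant curvature. The product of any null complete, globally hyperbolic surface with $\kappa_B\leq1$ and the unit two-sphere is null regular. The bifurcation sphere of the Kruskal spacetime shows that completeness is needed in Theorem \ref{thm:split}. The equator of the waist of de Sitter space shows that $S$ has to be essential.
\end{rem}

\section{Splitting theorems without a sign on the expansion}\label{sec:nosign}

We now give two situations in which a surface with signed expansion can be constructed. The first involves only the causal structure near a neck.

\begin{thm}[Rigidity of traversable wormholes]\label{thm:worm}
Let $(M,g)$ be null regular. Write $M=\R\times\Sigma$, where all slices are Cauchy surfaces and $\partial_t$ is future timelike, and let $S\subset\Sigma$ be a neck. Suppose that for some $t_1<t_2$ every point of $\{t_1\}\times S$ lies in the chronological past of every point of $\{t_2\}\times S$. Then the conclusions of Theorem \ref{thm:split} hold for some neck.
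\end{thm}

\begin{proof}
We may assume $t_1=0$, and we identify $\Sigma$ with $\{t=0\}$. By Lemma \ref{lem:ray} there is a future inextendible null geodesic $\gamma$ that starts on $\{t_2\}\times S$ and avoids $I^+(\{t_2\}\times\Sigma_-)$. Put $P=I^-(\gamma)$. By hypothesis $S\subset P$.

The set $P\cap\Sigma$ is connected. Indeed, any two of its points have a common point of $P$ in their future, and the two timelike curves leading to that point project along $\partial_t$ to a path in $P\cap\Sigma$. Moreover, $P\cap\Sigma_-$ is relatively compact. A timelike curve from a point of $\Sigma_-$ to $\gamma$ cannot meet $\{t_2\}\times\Sigma_-$ before reaching $\gamma$, so it has to pass through $[0,t_2]\times S$. Thus $P\cap\Sigma_-\subset J^-([0,t_2]\times S)$.

It follows that the complement of $\Sigma_+\cup\overline{P\cap\Sigma}$ in $\Sigma$ has a component $\Omega$ that is not relatively compact. Its boundary $\partial\Omega$ is contained in the compact set $\partial P\cap\Sigma_-$.

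Apply the time-reversed Lemma \ref{lem:ray} to $\Sigma\setminus\Omega$. This gives a past inextendible null geodesic $\eta^-$ from a point $y\in\partial\Omega$ that avoids $I^-(\Sigma\setminus\Omega)$. Since $P\cap I^-(\Sigma)\subset I^-(P\cap\Sigma)\subset I^-(\Sigma\setminus\Omega)$, it avoids $P$. It lies in $\overline P$, and hence in $\partial P$. By Theorem \ref{thm:gal}(1), a future inextendible null geodesic $\eta^+$ in $\partial P$ also starts at $y$. As $\partial P$ is achronal, $\eta=\eta^-\cup\eta^+$ is a null line.

Let $H$ be the totally geodesic null hypersurface given by Theorem \ref{thm:gal}(2). Locally, the past side of $H$ lies in $I^-(\eta)\subset P$, and its future side lies in $I^+(\eta)$, which is disjoint from $\overline P$. So $H\subset\partial P$. Let $C$ be the component of $H\cap\Sigma$ through $y$. It is disjoint from $S\subset P$ and therefore contained in $\partial P\cap\Sigma_-$. Thus $C$ is a compact, connected, two-sided hypersurface of $\Sigma$, and one of its null expansions vanishes.

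Near $y$, one side of $C$ lies in $\Omega$ and the other lies in $\Sigma_+\cup(P\cap\Sigma)$. Both of these sets are connected, disjoint from $C$, and not relatively compact. So $C$ is essential, and Corollary \ref{cor:essential} shows that it is a neck to which Theorem \ref{thm:split} applies.
\end{proof}

The hypothesis of Theorem \ref{thm:worm} holds for every neck if $M$ has a complete timelike Killing field. For any given $S$, it concerns only a compact part of the spacetime.

The second result uses surfaces of prescribed expansion, in the spirit of Gromov's $\mu$-bubbles, together with the weighted geodesic argument of Schoen and Yau \cite{SY}.

\begin{thm}[Splitting under the dominant energy condition]\label{thm:dec}
Let $(M^4,g)$ be null regular, with a complete orientable Cauchy surface $\Sigma$. Suppose that $\Sigma$ is the union of two noncompact domains $\Sigma_\pm$ with disjoint interiors and common boundary a compact surface $S$, not necessarily connected. If $\mu\geq|J|$ on $\Sigma$ and $\mu>|J|$ on $S$, then the conclusions of Theorem \ref{thm:split} hold for some neck.
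\end{thm}

\begin{proof}
Let $\rho$ be the signed distance from $S$ in $\Sigma$, positive in $\Sigma_+$. It is proper because $\Sigma$ is complete. Put $q=\mu-|J|\geq0$, and choose $\delta\in(0,1)$ and $q_0>0$ such that $q\geq q_0$ on $\{|\rho|\leq\delta\}$. Fix $R\geq3$ so large that
\begin{equation}\label{eq:R}
\frac{8}{3(R-1)}<\frac{\delta q_0}{2}.
\end{equation}

Let $W\subset\Sigma$ be a compact connected smooth domain with $\{|\rho|\leq R\}$ in its interior, and put $\partial_\pm W=\partial W\cap\Sigma_\pm$. Choose a smooth function $f$ on $W$ such that
\[
f=0\ \text{ on }\{|\rho|\leq R\},\qquad f\geq0\ \text{ on }W\cap\Sigma_-,\qquad f\leq0\ \text{ on }W\cap\Sigma_+ .
\]
Let $\gamma$ and $A$ be the metric and second fundamental form of $\Sigma$. Replacing $A$ by $A-\frac f2\gamma$ changes $\theta$ from $\theta_k$ to $\theta_k-f$. If $|f|$ is large enough on $\partial W$, Theorem \ref{thm:mots} applies to the new data. We obtain a compact surface $T$, homologous to $S$, on which $\theta_k=f$. For $\psi$ supported in $\{|\rho|<R\}$, inequality \eqref{eq:stab} holds with the original $\mu$ and $J$.

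Since $\Sigma_\pm$ are noncompact, $S$ is not null-homologous modulo $2$. So some component $T_0$ of $T$ is essential. By Corollary \ref{cor:essential} it suffices to show that $f$ does not take both signs on $T_0$.

Suppose that it does. Then $T_0$ meets both $\{\rho<-R\}$ and $\{\rho>R\}$. Choose a smooth open set $D\subset T_0\cap\{|\rho|<R\}$ that contains $T_0\cap\{|\rho|\leq R-1\}$. By \eqref{eq:stab}, the first Dirichlet eigenfunctions of $-\Delta+\kappa_T-q$ on the components of $D$ give a function $w>0$ on $D$ with
\[
\Delta w\leq(\kappa_T-q)\,w .
\]
Among the curves in $T_0\cap\{|\rho|\leq R-1\}$ from $\{\rho=1-R\}$ to $\{\rho=R-1\}$, let $c$ minimize $\int w\,ds$, and parametrize it by arc length $s$. Then $c$ is a minimizing geodesic of the metric $w^2\gamma|_{T_0}$. Along $c$, the Gauss curvature of this metric is
\[
w^{-2}(\kappa_T-\Delta\log w)\geq w^{-2}(q+a^2),\qquad a:=\frac{d}{ds}\log w .
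\]
Let $\psi$ vanish at the endpoints of $c$. The second variation formula, applied to a normal field of length $w^{1/2}\psi$ in the conformal metric, gives
\[
\int_cq\psi^2\,ds\leq\int_c\Bigl(\psi'^2+a\psi\psi'-\frac34a^2\psi^2\Bigr)ds\leq\frac43\int_c\psi'^2\,ds .
\]
Choose $s_0$ with $\rho(c(s_0))=0$. Since $\rho$ is $1$-Lipschitz, the function
\[
\psi(s)=\max\Bigl\{0,\ 1-\frac{|s-s_0|}{R-1}\Bigr\}
\]
vanishes at the endpoints of $c$. For this $\psi$ the left-hand side is at least $\delta q_0/2$, and the right-hand side equals $8/(3(R-1))$. This contradicts \eqref{eq:R}.
\end{proof}

Theorems \ref{thm:split}, \ref{thm:worm} and \ref{thm:dec} are cases (a), (b) and (c) of the splitting theorem in the introduction.

\section{Einstein spacetimes}\label{sec:einstein}

An Einstein metric satisfies the null energy condition, so for such metrics null regularity just means null completeness.

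\begin{thm}[Splitting of Einstein spacetimes]\label{thm:einstein}
Let $(M,g)$ satisfy the hypotheses of Theorem \ref{thm:split}, \ref{thm:worm} or \ref{thm:dec}, and assume $\Ric=\lambda g$. Then $\lambda\geq0$.
\begin{enumerate}
\item If $\lambda=0$, then $M$ is the isometric product of the Minkowski plane and a compact Ricci-flat manifold.
\item If $\lambda>0$, then $M$ is a twisted warped product in which $B$ is the Minkowski plane or the universal cover of a two-dimensional de Sitter space, and
\begin{equation}\label{eq:nh}
\Ric_h=\lambda h+\frac{\nabla^2\Gamma}{\Gamma}+\frac{K^\flat\otimes K^\flat-d\Gamma\otimes d\Gamma}{2\Gamma^2}.
\end{equation}
\end{enumerate}
\end{thm}

\begin{proof}
Equation \eqref{eq:nh} is \eqref{eq:ricver}, and \eqref{eq:richor} gives
\begin{equation}\label{eq:kB}
\kappa_B=\lambda\Gamma+\frac12\Delta\Gamma-\frac{|K|^2}{2\Gamma}.
\end{equation}
The left-hand side is a function on $B$ and the right-hand side is a function on $N$. So $\kappa_B$ is constant.

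Let $X$ be the complete simply connected Lorentzian surface of curvature $\kappa_B$. It is conformal to the Minkowski plane or to a strip in it, so it has global null coordinates. Since $B$ is simply connected, there is a local isometry $D:B\to X$. The level sets of the null coordinates $u,v$ of $B$ are connected. Hence, in null coordinates, $D(u,v)=(\alpha(u),\beta(v))$ with $\alpha$ and $\beta$ strictly monotone, and $D$ is injective. By null completeness, the image of $D$ contains both complete null geodesics through each of its points. Any two points of $X$ are joined by a broken null geodesic, so $D$ is onto.

Thus $B$ is isometric to $X$. Anti-de Sitter space is not globally hyperbolic, and therefore $\kappa_B\geq0$. Integrating \eqref{eq:kB} over $N$ gives
\[
0\leq\kappa_B\operatorname{vol}(N)=\lambda\int_N\Gamma-\int_N\frac{|K|^2}{2\Gamma}.
\]
So $\lambda\geq0$. If $\lambda=0$, then $K=0$ and $\kappa_B=0$. In that case $\Gamma$ is harmonic by \eqref{eq:kB}, hence constant, and $h$ is Ricci-flat by \eqref{eq:nh}.
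\end{proof}

In terms of the one-form $\xi=(K^\flat-d\Gamma)/\Gamma$, equation \eqref{eq:nh} reads
\[
\Ric_h=\lambda h+\tfrac12\,\xi\otimes\xi-\operatorname{Sym}\nabla\xi .
\]
This is the equation of an extremal horizon, and \eqref{eq:model} is the associated near-horizon geometry \cite{KL13,DL}. Its solutions on $N=S^2$ with $\lambda>0$ are known.

If $K=0$, then $\Gamma$ is constant and $h$ is round \cite{CRT}, and we obtain the Nariai spacetime. If $K\neq0$, the solution is axisymmetric and belongs to an extremal Kerr--de Sitter horizon \cite{KL09}; see also \cite[Section 4]{KL13}. The members of this family with $\kappa_B>0$ are the \emph{rotating Nariai} spacetimes \cite{BM}, for which the black hole horizon and the cosmological horizon coincide. The member with $\kappa_B=0$ is their \emph{ultracold} limit. Below, all of these are taken with $B$ simply connected.

\begin{thm}[Rigidity of the Nariai universes]\label{thm:nariai}
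Let $(M^4,g)$ be null geodesically complete with $\Ric=\lambda g$, $\lambda>0$. Suppose that $M$ has a Cauchy surface $\Sigma$ which is either
\begin{enumerate}
\item compact and not diffeomorphic to a spherical space form, or
\item complete with at least two ends.
\end{enumerate}
Then the universal cover of $M$ is isometric to the Nariai spacetime, to a rotating Nariai spacetime, or to the ultracold spacetime.
\end{thm}

\begin{proof}
We are free to pass to covering spaces. In the first case $\pi_1(\Sigma)$ is infinite by geometrization. A compact three-manifold without boundary and with infinite fundamental group has a finite cover with positive first Betti number. This follows from geometrization and Agol's theorem \cite{Agol}; see \cite{AFW}. An infinite cyclic cover of that finite cover is complete and has two ends. So it suffices to treat the second case, and we may assume that $\Sigma$ is orientable.

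A compact surface $S$ then divides $\Sigma$ into two noncompact domains. The Einstein tensor is $-\lambda g$, so $\mu=\lambda>0$ and $J=0$. Hence Theorem \ref{thm:dec} and Theorem \ref{thm:einstein}(2) apply. With $f=\sqrt\Gamma$, the trace of \eqref{eq:nh} is
\[
\kappa_N=\lambda+\frac{\Delta f}{f}+\frac{|K|^2}{4\Gamma^2},
\]
where $\kappa_N$ is the Gauss curvature of $h$. Since $\int_N\Delta f/f=\int_N|\nabla f|^2/f^2\geq0$, the Euler characteristic of $N$ is positive. The universal cover of $M$ is therefore a twisted warped product $B\times S^2$ that solves \eqref{eq:nh}, with $B$ complete of constant curvature $\kappa_B\geq0$. The classification quoted above finishes the proof.
\end{proof}

\begin{example}
All the spacetimes in the conclusions of Theorems \ref{thm:einstein} and \ref{thm:nariai} are globally hyperbolic and null complete. The preimage of a Cauchy curve in $B$ is a Cauchy hypersurface, because $N$ is compact. To see completeness, note that $\Gamma$ is bounded above and below, so it suffices to consider
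\[
\Gamma^{-1}g=g_B+\Gamma^{-1}h(dx+\fa K,\,dx+\fa K).
\]
For this metric the fibres are totally geodesic and $K$ is a Killing field. Along a geodesic, the vertical speed and the inner product with $K$ are therefore constant. The projection to $B$ solves the Lorentz force equation with constant charge in the constant field $d\fa$. Such curves are orbits of one-parameter groups of isometries of $B$, and so they are defined for all parameter values. In particular, neither the function $\Gamma$ nor the field $K$ can be omitted from \eqref{eq:model}.
\end{example}

Theorem \ref{thm:nariai} cannot be extended to a rigidity statement for spherical space forms, since small perturbations of de Sitter space remain complete \cite{Fri}. It thus settles the question of rigidity for closed four-dimensional vacuum universes with positive cosmological constant. We have not been able to decide whether the splitting theorem holds for every null regular spacetime with two ends, without any of (a), (b) and (c). A positive answer, applied to the product of a closed universe with a spacelike line, would include Bartnik's conjecture for causally geodesically complete spacetimes.

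\end{document}
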